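\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bK}{\mathbb K}
\newcommand{\e}{\mathrm e}
\newcommand{\nvol}{\widehat{\mathrm{vol}}}
\newcommand{\tR}{\widetilde R}
\newcommand{\ttau}{\widetilde\tau}
\DeclareMathOperator{\vol}{vol}
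\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{On minimizers of the normalized volume in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the normalized volume of a klt singularity of mixed characteristic has a minimizing valuation, which is unique up to scaling and quasi-monomial. We assume that the residue field is algebraically closed and that there is a log resolution; the latter is automatic in dimension at most three. We also show that the log canonical threshold is convex along geodesics of filtrations, and prove a degree formula for tame Galois covers. The minimizer is the limit of a Cauchy sequence for the Darvas metric. Test ideals built from the absolute integral closure take the place of the minimal model program.
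\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In what follows $(R,\fm,k)$ is a complete normal local domain of dimension $n\ge1$ and mixed characteristic $(0,p)$, with $k$ algebraically closed. We put $X=\Spec R$ and fix an effective $\bQ$-divisor $\Delta$ such that $K_X+\Delta$ is $\bQ$-Cartier.

Over a field of characteristic $0$, a klt singularity carries a canonical valuation: the minimizer of the normalized volume of C.~Li \cite{Li18}. Its existence, quasi-monomiality and uniqueness are theorems of Blum \cite{Blu18}, Xu \cite{Xu20} and Xu--Zhuang \cite{XZ21}, and its graded ring is finitely generated by \cite{XZ25}. This valuation is the foundation of local K-stability. The proofs use multiplier ideals, resolutions of arbitrary ideals and boundedness of complements, which are not available in mixed characteristic.

Qi \cite{Qi24}, building on \cite{BLQ24} and with local volumes in view, equipped the space of filtrations of a local ring with a Darvas metric $d_1$ that makes sense in every characteristic. We use this metric to construct the canonical valuation in mixed characteristic.

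\subsection{Minimizers of the normalized volume}

The \emph{local volume} of a klt pair is
\[
\nvol(X,\Delta)\coloneqq\inf_E A_{X,\Delta}(E)^n\vol(\ord_E),
\]
where $E$ runs over the prime divisors over $X$ centered at $\fm$. In Section \ref{sec:A} we construct a lower semicontinuous function $A$ on the space $\Val$ of all real valuations centered at $\fm$. It equals the usual log discrepancy on quasi-monomial valuations. Put $\nvol(v)\coloneqq A(v)^n\vol(v)$, with $\nvol(v)=\infty$ if $A(v)=\infty$.

\begin{theorem}\label{thm:main}
Assume that $(X,\Delta)$ is klt and has a log resolution. Then
\begin{enumerate}
\item the function $\nvol$ has a minimizer $v\in\Val$, which is unique up to scaling,
\item $v$ is quasi-monomial, and $\nvol(v)=\nvol(X,\Delta)\in(0,n^n]$, and
\item if $w\in\Val$ and $A(w)=A(v)=1$, then
\[
d_1(v,w)^2\le\big(\nvol(w)-\nvol(v)\big)\big(\nvol(w)+3\,\nvol(v)\big).
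\]
\end{enumerate}
\end{theorem}

There is no restriction on $p$. Log resolutions exist when $n\le3$ (see \cite{CP19} and \cite[\S2]{BMP23}), so the theorem covers all klt pairs of dimension at most three. In general we need one resolution of the pair itself, and only to obtain the Izumi inequality \eqref{eq:izumi}.

\subsection{Convexity of log canonical thresholds}

Let $\Fil$ be the set of linearly bounded $\fm$-filtrations. For $\fa_\bullet\in\Fil$ let $\lct(\fa_\bullet)\coloneqq\inf_E A_{X,\Delta}(E)/\ord_E(\fa_\bullet)$, with $E$ as above. In characteristic $0$, an inequality of the following kind is the key step of \cite{XZ21}.

\begin{theorem}\label{thm:lct}
Under the assumptions of Theorem \ref{thm:main},
\begin{enumerate}
\item $\lct(\fa_\bullet)=\inf_{w\in\Val}A(w)/w(\fa_\bullet)$ for every $\fa_\bullet\in\Fil$, and
\item if $\fa_{\bullet,t}$ is the geodesic between $\fa_{\bullet,0},\fa_{\bullet,1}\in\Fil$, then
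\[
\lct(\fa_{\bullet,t})\le(1-t)\lct(\fa_{\bullet,0})+t\lct(\fa_{\bullet,1}).
\]
\end{enumerate}
\end{theorem}

\subsection{Finite covers}

Uniqueness controls the behavior of local volumes under covers, as it does in characteristic $0$ \cite{XZ21,Liu26}.

\begin{theorem}\label{thm:degree}
Let $(X,\Delta)$ be as in Theorem \ref{thm:main}. Let $\pi\colon X'\to X$ be a finite Galois cover with group $G$, with $X'$ normal and connected. Assume $\pi^*(K_X+\Delta)=K_{X'}+\Delta'$ with $\Delta'\ge0$. Then the conclusions of Theorem \ref{thm:main} hold for $(X',\Delta')$, and
\[
\nvol(X',\Delta')\ge|G|\cdot\nvol(X,\Delta),
\]
with equality if $p\nmid|G|$.
\end{theorem}

\subsection{Ideas of the proof}

We define $A$ on all seminorms, by measuring how far test ideals can lower values. It is convex along geodesics. The multiplicity is uniformly convex for $d_1$, so minimizing sequences are Cauchy, and this gives existence and uniqueness at once.

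The main step is Proposition \ref{prop:jets}. If $\gr_vR$ has transcendence degree less than $n$, a count of jets gives a variation of $v$ whose effect on the volume outweighs its effect on $A$. The variation lives on a power series ring over $R$ and is then restricted to $R$.

Several ingredients are borrowed. The definition of $A$ is modeled on the valuative description of multiplier ideals \cite{BFJ08,JM12}, and on Canton's log discrepancy in characteristic $p$ \cite{Can17}. The test ideals come from \cite{MS21,BMP23,TY23,HLS24} and rest on Bhatt's theorems \cite{Bha20}. Lemmas \ref{lem:sum} and \ref{lem:restr} are versions of known summation and restriction properties (cf.\ \cite{BMP24}), and Proposition \ref{prop:compare}(2) is close to the global generation arguments of \cite{BMP23,HLS24}. The use of geodesics for uniqueness is due to \cite{XZ21,BLQ24}. The bound $n^n$ in characteristic $0$ is due to \cite{LX19}.

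\medskip
\noindent\textbf{Organization of the paper.}
Section \ref{sec:prelim} collects the facts on test ideals. Section \ref{sec:A} studies the function $A$. Minimizers are constructed in Section \ref{sec:d1} and shown to be quasi-monomial in Section \ref{sec:qm}. The theorems above are deduced in Section \ref{sec:proof}. Section \ref{sec:disc} explains what remains open.

\medskip
\noindent\textbf{Notation.}
We write $K$ for the fraction field of $R$, $R^+$ for the integral closure of $R$ in an algebraic closure $\overline K$, and $W=W(k)\subset R$ for the Witt vectors. Bars denote initial forms.

\section{Preliminaries}\label{sec:prelim}

Nothing in this section or the next requires $(X,\Delta)$ to be klt, unless we say so.

\subsection{Seminorms and filtrations}

A \emph{seminorm} is a function $\chi\colon R\to[0,\infty]$ such that $\chi(0)=\infty$, $\chi(1)=0$, $\chi(f-g)\ge\min\{\chi(f),\chi(g)\}$ and $\chi(fg)\ge\chi(f)+\chi(g)$. Its \emph{homogenization} is the seminorm $\widehat\chi(f)=\lim_j\chi(f^j)/j$, and $\chi$ is \emph{homogeneous} if $\chi=\widehat\chi$. A \emph{valuation on $R$} is a multiplicative seminorm that is finite on $R\setminus\{0\}$. It belongs to $\Val$ if it is positive on $\fm$. We put $\fa_\lambda(\chi)=\{\chi\ge\lambda\}$.

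The multiplicity of an $\fm$-filtration is
\[
\e(\fa_\bullet)=\lim_{\lambda\to\infty}\frac{\ell(R/\fa_\lambda)}{\lambda^n/n!}=\inf_{m}\frac{\e(\fa_m)}{m^n},
\]
see \cite{Cut14}, and $\vol(v)=\e(\fa_\bullet(v))$. As in \cite{Qi24}, the Darvas metric and the geodesics are given by
\[
d_1(\fa_\bullet,\fb_\bullet)=2\e(\fa_\bullet\cap\fb_\bullet)-\e(\fa_\bullet)-\e(\fb_\bullet),
\qquad
\fa_{\lambda,t}=\sum_{(1-t)x+ty=\lambda}\fa_{x,0}\cap\fa_{y,1}.
\]
We apply both to valuations through their filtrations.

For $v\in\Val$ with residue field $k_v$, let $d(v)$ be the rational rank of $v$ plus $\operatorname{trdeg}_kk_v$. By \cite{Abh56}, $d(v)\le n$, and if $d(v)=n$ then the value group and the extension $k_v/k$ are finitely generated. We also use \emph{Perron's lemma}: given finitely many nonnegative elements of a finitely generated subgroup of $\bR$, the subgroup has a basis of positive elements in which they have nonnegative coordinates.

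\subsection{Models and log discrepancies}

Fix a finite extension $Q=W[[x_2,\dots,x_n]]\subset R$. For a normal domain $S$ finite over $Q$, the trace form identifies $\omega_S=\Hom_Q(S,Q)$ with the inverse different. Thus $\omega_R=R(K_X)\subset K$ with $K_X\ge0$. Fix $r\ge1$ and $h\in R$ with $r(K_X+\Delta)=\operatorname{div}(h)$.

A \emph{model} is a projective birational morphism $Y\to X$ with $Y$ normal. We regard $\omega_Y$ as a subsheaf of $K$. A \emph{log resolution} is a regular model on which the crepant pullback of $\Delta$ has simple normal crossing support. If $\eta$ generates $\omega_Y$ at the generic point of a prime divisor $E$, then
\[
A_{X,\Delta}(E)=1-\ord_E(\eta)-\ord_E(h)/r.
\]

Let $\xi\in Y$ be a regular point over $\fm$, with regular parameters $y_1,\dots,y_\rho$, and let $\eta$ generate $\omega_{Y,\xi}$. For $\alpha\in\bR_{>0}^\rho$, the valuation $v_\alpha$ is defined on $\cO_{Y,\xi}$ by the ideals $(y^\beta:\alpha\cdot\beta\ge\lambda)$. Such valuations are called \emph{quasi-monomial}, and their log discrepancy is
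\begin{equation}\label{eq:qm}
A_{X,\Delta}(v_\alpha)=\textstyle\sum_i\alpha_i-v_\alpha(\eta)-v_\alpha(h)/r.
\end{equation}
For rational $\alpha$ the valuation is divisorial, and \eqref{eq:qm} agrees with the previous formula, as one sees by blowing up strata. Both \eqref{eq:qm} and $\vol(v_\alpha)$ are continuous in $\alpha$, since $\alpha\le t\alpha'$ implies $v_\alpha\le tv_{\alpha'}$.

\subsection{Absolute integral closures}

For an integral scheme $Y$, write $Y^+$ for its normalization in an algebraic closure of its function field. We quote the following results.

\begin{theorem}\label{thm:bhatt}
Let $(\cO,\mathfrak n)$ be an excellent local domain of mixed characteristic $(0,p)$.
\begin{enumerate}
\item \cite[\S5]{Bha20} We have $H^i_{\mathfrak n}(\cO^+)=0$ for $i<\dim\cO$. A system of parameters beginning with $p$ is a regular sequence on $\cO^+$.
\item \cite[\S3]{Bha20} For a model $Y$, the map $R^+/p\to R\Gamma(Y^+,\cO_{Y^+}/p)$ is an isomorphism. Hence so is $H^n_\fm(R^+)\to H^n_\fm(Y^+,\cO_{Y^+})$.
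\item \cite[\S3]{BMP23} If $Y$ is integral, projective, surjective and generically finite over $X$, and $L$ is ample on $Y$, then $H^i_\fm(Y^+,L^{-1})=0$ for $i<n$.
\item \cite{RS24} If $J\subset\cO$ is generated by $q$ elements and $j\ge1$, then $\overline{J^{j+q-1}}\subset J^j\widehat{\cO^+}$, where the completion is $p$-adic.
\end{enumerate}
\end{theorem}

By (1), elements $b_\alpha$ lifting a $k$-basis of $R^+/\fm_QR^+$ form a basis of $R^+/\fm_Q^iR^+$ over $Q/\fm_Q^i$ for every $i$. Therefore, for a finite $Q$-module $M$,
\begin{equation}\label{eq:free}
\Hom_Q(R^+,M)\cong\textstyle\prod_\alpha M,\qquad\phi\mapsto(\phi(b_\alpha))_\alpha .
\end{equation}

We also use Grothendieck duality in this form. For a quasi-coherent sheaf $\cF$ on a model $Y$, the module $\Hom_Y(\cF,\omega_Y)$ is the Matlis dual of $H^n_\fm(Y,\cF)$, and the pairing factors through $H^n_\fm(Y,\omega_Y)$.

\subsection{Test ideals}

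For a normal domain $S\subset R^+$ finite over $Q$, and $z\in\overline K$, put
\[
M_S(z)\coloneqq\{\Phi(z):\Phi\in\Hom_S(R^+,\omega_S)\},\qquad\tau(z)\coloneqq M_R(h^{1/r}z).
\]
Here $\Phi$ is extended to $\overline K$ by linearity. Clearly $\tau(gz)=g\tau(z)$ for $g\in K$, and $\tau(bz)\subset\tau(z)$ for $b\in R^+$. In particular $\tau(f^t)$, for $f\in K^\times$ and $t\in\bQ$, does not depend on the choice of roots.

Moreover $\tau(1)\subset R$. Indeed, at a prime divisor $D\subset X$ we have $\ord_D(h)/r\ge\ord_DK_X$, so $h^{1/r}$ is divisible in $(R^+)_D$ by a local equation of $K_X$.

\begin{lemma}\label{lem:sum}
Let $f=f_1+\dots+f_q$ with $f,f_j\in R\setminus\{0\}$, and let $t\in\bQ_{>0}$ and $\epsilon>0$. Then
\[
\tau(f^t)\subset\sum\tau(f_1^{t_1}\cdots f_q^{t_q}),
\]
where the sum is over $t_j\in\bQ_{\ge0}$ with $\sum_jt_j\ge t-\epsilon$.
\end{lemma}

\begin{proof}
Choose $N$ such that $Nt$ is an integer, $Nt\ge q$ and $q/N\le\epsilon$. In the ring $R[f^t,f_1^{1/N},\dots,f_q^{1/N}]$ let $J$ be generated by the $f_j^{1/N}$. Then $f^t$ is integral over $J^{Nt}$. By Theorem \ref{thm:bhatt}(4), $f^t\in J^{Nt-q+1}R^++p^iR^+$ for every $i$. So $\tau(f^t)$ lies in the stated ideal modulo every $p^i$, and Krull's intersection theorem applies.
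\end{proof}

\begin{lemma}\label{lem:galois}
Let $S_0\subset S$ be normal subrings of $R^+$ finite over $Q$, with $S$ Galois over $S_0$. Then $M_{S_0}(z)=\Tr M_S(z)$. If a power of $z$ lies in $S_0$, then $M_{S_0}(z)\subset M_S(z)$.
\end{lemma}

\begin{proof}
The first claim is adjunction, since $\omega_S=\Hom_{S_0}(S,\omega_{S_0})$. For the second, extend $\sigma\in\operatorname{Gal}(S/S_0)$ to $\overline K$. If $\Phi\in\Hom_S(R^+,\omega_S)$, then so is $\sigma\Phi\sigma^{-1}$, and it maps $\sigma z$ to $\sigma\Phi(z)$. Since $\sigma z/z$ is a root of unity, the module $M_S(z)$ is Galois stable. Hence it contains its traces.
\end{proof}

\begin{lemma}\label{lem:test}
There are a constant $C_0$ and a positive integer multiple $c\in\fm$ of $h$ with the following property. If $0\ne g\in\fm$ and $0<t<1/(C_0\ord_\fm g)$, then $c\in\tau(g^t)$.
\end{lemma}

\begin{proof}
Let $f\in Q$ be the norm of $g$, so $f\in gR$. Then $\ord_{\fm_Q}(f)$ is a fixed linear combination of the values of $g$ under the finitely many extensions of $\ord_{\fm_Q}$ to $K$. These are divisorial valuations centered at $\fm$. So Izumi's theorem \cite{Ree89} gives $\ord_{\fm_Q}(f)\le C_0\ord_\fm(g)$.

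Hence $t\ord_{\fm_Q}(f)<1$, and $f^t\notin\fm_QR^+$. By \eqref{eq:free}, $1\in M_Q(f^t)$. Let $S$ be the Galois closure of $R$ over $Q$, and let $m$ be its degree over $R$. By Lemma \ref{lem:galois}, $1\in M_S(f^t)$, and so $m\in M_R(f^t)$. Thus $mh\in M_R(hf^t)\subset\tau(g^t)$. Take $c=pmh$.
\end{proof}

We fix this element $c$. Now let $\tR=R[[T_1,\dots,T_e]]$, with the subring $\widetilde Q=Q[[T]]$ and the same $h$ and $r$. Then $\omega_{\tR}=\omega_R[[T]]$, and everything above applies to $\tR$. Write $\ttau$ for its test ideals.

\begin{lemma}\label{lem:restr}
\begin{enumerate}
\item If $z\in R^+$, then $\ttau(z)\subset\tau(z)\tR$.
\item Let $F\in\tR$ have constant term $f\ne0$, let $t\in\bQ_{>0}$, and put $T^\circ=(T_1\cdots T_e)^{1-1/M}$ for an integer $M\ge1$. Then every element of $\tau(f^t)$ is the constant term of an element of $\ttau(T^\circ F^t)$.
\end{enumerate}
\end{lemma}

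\begin{proof}
(1) Restrict a map $\tR^+\to\omega_R[[T]]$ to $R^+$ and take the coefficient of a monomial. The result lies in $\Hom_R(R^+,\omega_R)$.

(2) Extend $T\mapsto0$ to a ring homomorphism $\pi\colon\tR^+\to R^+$. Let $\Phi\in\Hom_R(R^+,\omega_R)$ correspond by adjunction to $\phi\in\Hom_Q(R^+,Q)$. Apply \eqref{eq:free} over the regular ring $Q'=Q[[T_1^{1/M},\dots,T_e^{1/M}]]$. It shows that $\phi\circ\pi$ lifts to a $Q'$-linear map $\tR^+\to Q'$.

Compose this lift with the coordinate of $T^\circ$ in the monomial basis of $Q'$ over $\widetilde Q$. We get $\widetilde\phi\colon\tR^+\to\widetilde Q$ with $\widetilde\phi(T^\circ z)\equiv\phi(\pi z)$ modulo $(T)$, for all $z\in\tR^+$. The corresponding $\widetilde\Phi\colon\tR^+\to\omega_{\tR}$ therefore satisfies $\widetilde\Phi(T^\circ z)\equiv\Phi(\pi z)$. Take $z=h^{1/r}F^t$.
\end{proof}

\section{Log discrepancies of seminorms}\label{sec:A}

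\subsection{From seminorms to valuations}

\begin{definition}
The \emph{log discrepancy} $A(\chi)$ of a seminorm $\chi$ is the infimum of the real numbers $a$ such that
\[
\chi(x)+a\ge t\chi(f)\qquad\text{for all }0\ne f\in R,\ t\in\bQ_{>0},\ x\in\tau(f^t).
\]
\end{definition}

For a valuation $w$ on $R$, clearing denominators gives
\begin{equation}\label{eq:sup}
A(w)=\sup\{w(z)-w(x)\},
\end{equation}
where $z\in\overline K{}^\times$ has a power in $K$ and $0\ne x\in\tau(z)$. So $A$ is homogeneous of degree one, and lower semicontinuous for pointwise convergence of valuations.

\begin{proposition}\label{prop:extract}
Let $\chi$ be a seminorm with $A(\chi)\le a$ and $\chi(c)<\infty$. Then
\begin{equation}\label{eq:lin}
\chi(f)\le C_0\,(\chi(c)+a)\ord_\fm(f)\qquad\text{for }0\ne f\in R.
\end{equation}
Moreover, for every $0\ne g\in cR$ there is a valuation $w\ge\chi$ on $R$ with $A(w)\le a$ and $w(g)=\widehat\chi(g)$.
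\end{proposition}

\begin{proof}
Inequality \eqref{eq:lin} follows from Lemma \ref{lem:test}. For the rest we follow Berkovich's proof that the spectrum of a Banach ring is nonempty \cite[\S1.2]{Ber90}.

Since $\tau(f^t)=\tau((f^j)^{t/j})$, we have $A(\widehat\chi)\le a$. Also $\widehat\chi(c)\le(\chi(c)+a)/t$ for small $t>0$, because $c\in\tau(c^t)=\tau((c^j)^{t/j})$. So we may assume that $\chi$ is homogeneous.

Let $\psi$ be a homogeneous seminorm with $A(\psi)\le a$, and let $\psi(b)<\infty$. Then
\[
\psi_b(f)\coloneqq\lim_{j\to\infty}\big(\psi(b^jf)-j\psi(b)\big)
\]
is an increasing limit. It defines a homogeneous seminorm $\psi_b\ge\psi$ with $\psi_b(bf)=\psi(b)+\psi_b(f)$. If $t=i/N$ and $x\in\tau(f^t)$, then $b^{ji}x\in\tau((b^{jN}f)^t)$. Letting $j\to\infty$ gives $A(\psi_b)\le a$.

Consider the homogeneous seminorms $\psi\ge\chi$ such that $A(\psi)\le a$ and $\psi(gf)=\chi(g)+\psi(f)$ for all $f$. This set contains $\chi_g$ and is closed under suprema of chains. So it has a maximal element $w$. We have $w(c)\le w(g)=\chi(g)<\infty$, so $w$ is finite on $R\setminus\{0\}$ by \eqref{eq:lin}. For $b\ne0$ the seminorm $w_b$ belongs to the same set, hence $w_b=w$. This says that $w$ is multiplicative.
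\end{proof}

\subsection{Comparison with birational geometry}

\begin{proposition}\label{prop:compare}
Let $Y$ be a model.
\begin{enumerate}
\item For every prime divisor $E\subset Y$, we have $A(\ord_E)\le A_{X,\Delta}(E)$.
\item Let $y\in Y$ be a regular closed point with regular parameters $y_1,\dots,y_n$, and let $\eta$ generate $\omega_{Y,y}$. Let $w$ be a valuation that is nonnegative on $\cO_{Y,y}$. For $0\ne g\in\fm_y$ and $\theta\in[0,1]$,
\[
A(w)\ge(1-\theta)\sum_iw(y_i)+\theta\,\frac{w(g)}{\ord_y(g)}-w(\eta)-\frac{w(h)}r.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By Theorem \ref{thm:bhatt}(2) and duality, every $\Phi\in\Hom_R(R^+,\omega_R)$ maps $\cO_{Y^+}$ into $\omega_Y$. Let $\eta$ generate $\omega_Y$ at the generic point of $E$. Then
\[
\ord_E\Phi(h^{1/r}f^t)\ge\ord_E(\eta)+\lfloor\ord_E(h)/r+t\ord_E(f)\rfloor>t\ord_E(f)-A_{X,\Delta}(E).
\]

(2) We may assume $\theta\in\bQ_{>0}$. Write $Y$ as the blowup of an ideal $\fb$. Let $L=\fb\cO_Y$, with generator $l$ at $y$, and put $\cO=\cO_{Y,y}$. For $a\in\bQ_{>0}$ let $\cF_a\subset\overline K$ be the direct image on $Y$ of the sheaf $L^{-a}$ on $Y^+$. Its stalk at $y$ is $l^{-a}\cO^+$. By Theorem \ref{thm:bhatt}(1) and (3),
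\begin{equation}\label{eq:van}
H^i_y(\cF_a)=H^i_\fm(Y,\cF_a)=0\qquad\text{for }i<n.
\end{equation}

Take $s\in\bQ_{>0}$ with $s\ord_y(g)<\theta$. An extension of $\ord_y$ shows that $g^s\notin(y_1^\theta,\dots,y_n^\theta)\cO^+$. Since $\cO^+$ has no local cohomology below degree $n$, the class
\[
\zeta=[g^s/(y_1\cdots y_n)^\theta]\in H^n_y(\cO^+)
\]
is nonzero.

Fix $a$. By prime avoidance there are $s_1,\dots,s_n\in H^0(Y,L^m)$, for some $m$, whose common zero locus is a finite set of closed points containing $y$. Choose $N>nm/a$. There is a monomial $u$ in the elements $(s_i/l^m)^{1/N}\in\cO^+$ such that $u\zeta$ is nonzero and is killed by all of them. Consider the Koszul complex of the $s_i^{1/N}$,
\[
\mathcal K=\big[\cF_a\to\cF_{a-m/N}^{\oplus n}\to\dots\to\cF_{a-nm/N}\big].
\]
It is exact outside the finite set. Hence $R\Gamma_y(\mathcal K)$ is a direct summand of $R\Gamma_\fm(Y,\mathcal K)$. By \eqref{eq:van}, the degree $n$ cohomology of either complex is the kernel of the map $H^n(\mathcal K^0)\to H^n(\mathcal K^1)$, taken with the same supports. Therefore $l^{-a}u\zeta\in H^n_y(\cF_a)$ has nonzero image in $H^n_\fm(Y,\cF_a)$.

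By duality some $\Phi\colon\cF_a\to\omega_Y$ maps $l^{-a}u\zeta$ to a nonzero class in $H^n_y(\omega_Y)$. That class is $[\Phi(z)/y_1\cdots y_n]$, where
\[
z=l^{-a}u\,g^s(y_1\cdots y_n)^{1-\theta}.
\]
So $\Phi(z)$ generates $\omega_{Y,y}$. On global sections $\Phi$ restricts to a map $R^+\to\omega_R$, and so $\Phi(z)\in\tau(h^{-1/r}z)$. Now \eqref{eq:sup} gives $A(w)\ge w(z)-w(h)/r-w(\eta)$. Use $w(u)\ge0$, and let $a\to0$ and $s\to\theta/\ord_y(g)$.
\end{proof}

\begin{corollary}\label{cor:izumi}
We have $A=A_{X,\Delta}$ on quasi-monomial valuations. If $(X,\Delta)$ is klt and has a log resolution, then there is a constant $C$ such that
\begin{equation}\label{eq:izumi}
w(f)\le C\,A(w)\ord_\fm(f)\qquad\text{for all }w\in\Val,\ 0\ne f\in\fm.
\end{equation}
\end{corollary}

\begin{proof}
For $v_\alpha$ as in \eqref{eq:qm}, apply Proposition \ref{prop:compare}(2) with $\theta=0$ at a general closed point of the closure of $\xi$. This gives $A\ge A_{X,\Delta}$. The opposite inequality holds for rational $\alpha$ by part (1), and for all $\alpha$ by lower semicontinuity.

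Let $Y$ be a log resolution. Choose $b\in[0,1)$ at least as large as all coefficients of the crepant pullback of $\Delta$. Given $w$, choose a closed point $y$ in the closure of its center, and parameters adapted to that divisor. Then $w(\eta)+w(h)/r\le b\sum_iw(y_i)$. Taking $\theta=1-b$ and $g=c$ gives
\[
A(w)\ge(1-b)\,w(c)/\ord_y(c).
\]
The function $\ord_y(c)$ is upper semicontinuous, hence bounded, on $Y$. Combine this with \eqref{eq:lin}.
\end{proof}

Inequality \eqref{eq:izumi} implies that $A>0$ on $\Val$, and that
\begin{equation}\label{eq:pos}
A(w)^n\vol(w)\ge\e(\fm)/C^n\qquad\text{if }A(w)<\infty.
\end{equation}

\subsection{Geodesics and restriction}

\begin{proposition}\label{prop:geod}
Let $v_0,v_1\in\Val$ have finite log discrepancy, and let $\fa_{\bullet,t}$ be the geodesic between them. For each $t\in[0,1]$ there is $w\in\Val$ with
\[
\fa_{\bullet,t}\subset\fa_\bullet(w)\qquad\text{and}\qquad A(w)\le(1-t)A(v_0)+tA(v_1).
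\]
\end{proposition}

\begin{proof}
Let $\chi$ be the order function of $\fa_{\bullet,t}$, and put $\psi=(1-t)v_0+tv_1\le\chi$. An element $0\ne f\in\fa_{\lambda,t}$ is a sum of elements $f_j$ with $\psi(f_j)\ge\lambda$. Let $x\in\tau(\prod f_j^{s_j})$. Applying \eqref{eq:sup} to both $v_0$ and $v_1$ gives
\[
\chi(x)\ge\psi(x)\ge\lambda\textstyle\sum_js_j-(1-t)A(v_0)-tA(v_1).
\]
So Lemma \ref{lem:sum} yields $A(\chi)\le(1-t)A(v_0)+tA(v_1)$. Also $\chi(c)<\infty$, since $\fa_{\lambda,t}\subset\fa_\lambda(v_0)+\fa_\lambda(v_1)$ and both $v_i$ are linearly bounded by \eqref{eq:lin}. Apply Proposition \ref{prop:extract}.
\end{proof}

\begin{proposition}\label{prop:restr}
Let $\tR=R[[T_1,\dots,T_e]]$.
\begin{enumerate}
\item Let $v\in\Val$ and $\theta\in\bR_{\ge0}^e$. Define a valuation on $\tR$ by $u(\sum g_\beta T^\beta)=\min_\beta(v(g_\beta)+\theta\cdot\beta)$. Then $A(u)\le A(v)+\sum_i\theta_i$.
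\item Let $u$ be any valuation on $\tR$ with $A(u)<\infty$. There is a valuation $w$ on $R$ such that $w(F(0))\ge u(F)$ for all $F\in\tR$, and $A(w)\le A(u)-\sum_iu(T_i)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) An element $F\ne0$ lies in the ideal generated by finitely many of its terms $g_\beta T^\beta$. By Lemmas \ref{lem:sum} and \ref{lem:restr}(1), $\ttau(F^t)$ lies in a sum of ideals
\[
T^{\lfloor\gamma\rfloor}\,\tau\big(\textstyle\prod g_\beta^{t_\beta}\big)\tR,\qquad\gamma=\sum t_\beta\beta,\quad\sum t_\beta\ge t-\epsilon.
\]
On each of these, $u\ge(t-\epsilon)u(F)-A(v)-\sum_i\theta_i$.

(2) Define a seminorm by $\chi(f)=\sup\{u(F):F(0)=f\}$. It is finite on $R\setminus\{0\}$, by \eqref{eq:lin} for $\tR$. Lemma \ref{lem:restr}(2) and \eqref{eq:sup} give $A(\chi)\le A(u)-(1-1/M)\sum_iu(T_i)$ for all $M$. Apply Proposition \ref{prop:extract}.
\end{proof}

\section{The Darvas metric and existence of minimizers}\label{sec:d1}

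\subsection{Volume estimates}

The first estimate below is the argument of \cite[Proposition 3.12]{BLQ24} and \cite[\S4.3]{Qi24}.

\begin{lemma}\label{lem:vol}
Let $v,w\in\Val$ and $0\ne f\in\fm$.
\begin{enumerate}
\item If $v(f)<w(f)$, then $d_1(v,w)\ge(1-v(f)/w(f))^n\vol(v)$.
\item If $v\le w$, then $w(f)\vol(w)\le v(f)\vol(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $\lambda=mw(f)$. Multiplication by $f^m$ embeds $R/\fa_{\lambda-mv(f)}(v)$ in $\fa_\lambda(w)/(\fa_\lambda(w)\cap\fa_\lambda(v))$. Divide lengths by $\lambda^n/n!$ and let $m\to\infty$.

(2) Put $H(\lambda)=\ell(R/\fa_\lambda(v))$. Then $\ell(R/(f,\fa_\lambda(v)))=H(\lambda)-H(\lambda-v(f))$. Hence
\[
v(f)\vol(v)=\lim_{\Lambda\to\infty}\frac{n!}{\Lambda^n}\int_0^\Lambda\ell\big(R/(f,\fa_\lambda(v))\big)\,d\lambda,
\]
and the right side can only decrease when $v$ increases.
\end{proof}

\begin{proposition}\label{prop:uc}
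Let $v_0,v_1\in\Val$ be linearly bounded, and let $\fc_\bullet$ be the midpoint of the geodesic between them. Then
\[
d_1(v_0,v_1)^2+4\,\e(\fc_\bullet)^2\le\big(\vol(v_0)+\vol(v_1)\big)^2.
\]
\end{proposition}

\begin{proof}
Write $\fa_\bullet,\fb_\bullet$ for the two filtrations. Let $\mu$ be the discrete measure on $\bR^2_{\ge0}$ whose mass at $(x,y)$ is the length of
\[
(\fa_x\cap\fb_y)/(\fa_{>x}\cap\fb_y+\fa_x\cap\fb_{>y}).
\]
These are the graded pieces of the finite filtration that $\fb_\bullet$ induces on $\fa_x/\fa_{>x}$, and symmetrically. Thus $\mu\{x<\lambda\}=\ell(R/\fa_\lambda)$ and $\mu\{y<\lambda\}=\ell(R/\fb_\lambda)$. An $\fm$-primary ideal containing $\fa_x\cap\fb_y$ surjects onto the piece at $(x,y)$. So
\[
\mu\{x+y<2\lambda\}\ge\ell(R/\fc_\lambda),\qquad\mu\{\min(x,y)<\lambda\}\ge\ell(R/\fa_\lambda\cap\fb_\lambda).
\]
Put $P_0=\beta^ne^{-\beta x}$ and $P_1=\beta^ne^{-\beta y}$. Take Laplace transforms in $\lambda$ and let $\beta\to0^+$. We obtain $\int P_i\,d\mu\to\vol(v_i)$, together with
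\[
\liminf\int\sqrt{P_0P_1}\,d\mu\ge\e(\fc_\bullet),\qquad\liminf\int|P_0-P_1|\,d\mu\ge d_1(v_0,v_1).
\]
The second inequality uses $|P_0-P_1|=2\max(P_0,P_1)-P_0-P_1$. The proposition now follows from the Cauchy--Schwarz inequality, in the form used by Le Cam:
\[
\Big(\int|P_0-P_1|\,d\mu\Big)^2\le\Big(\int(P_0+P_1)\,d\mu\Big)^2-4\Big(\int\sqrt{P_0P_1}\,d\mu\Big)^2.\qedhere
\]
\end{proof}

\subsection{A convex minimization problem}

Fix $\epsilon>0$. Let $\mathcal C$ be either $\Val$, or $\{w\in\Val:w(\fa_\bullet)\ge1\}$ for some $\fa_\bullet\in\Fil$. The latter condition means $\fa_\bullet\subset\fa_\bullet(w)$. Put
\[
\cE(w)\coloneqq A(w)+\epsilon\vol(w).
\]

\begin{proposition}\label{prop:min}
If \eqref{eq:izumi} holds, then $\cE$ has a unique minimizer on $\mathcal C$.
\end{proposition}

\begin{proof}
The set $\mathcal C$ contains a divisorial valuation, so $\cE_0=\inf_{\mathcal C}\cE$ is finite. Let $v_0,v_1\in\mathcal C$ have finite $\cE$, with volumes $V_0,V_1$ and midpoint $\fc_\bullet$. The valuation given by Proposition \ref{prop:geod} lies in $\mathcal C$ and has volume at most $\e(\fc_\bullet)$. Hence
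\[
2\cE_0\le A(v_0)+A(v_1)+2\epsilon\,\e(\fc_\bullet).
\]
Together with Proposition \ref{prop:uc}, this gives
\begin{equation}\label{eq:cauchy}
d_1(v_0,v_1)^2\le\frac{2(V_0+V_1)}{\epsilon}\big(\cE(v_0)+\cE(v_1)-2\cE_0\big).
\end{equation}

Along a minimizing sequence $(v_j)$, both $A$ and $\vol$ are bounded above. By \eqref{eq:pos}, $\vol$ is also bounded away from $0$. The sequence is $d_1$-Cauchy by \eqref{eq:cauchy}. Lemma \ref{lem:vol}(1) then shows that for every $\delta>0$ we have $v_j\ge(1-\delta)v_i$ on all of $R$, for all large $i$ and $j$.

So $v_j$ converges to some $v\in\mathcal C$, with $v_j/v\to1$ uniformly on $\fm\setminus\{0\}$. Therefore $\vol(v_j)\to\vol(v)$, and $v$ is a minimizer by lower semicontinuity of $A$. Uniqueness follows from \eqref{eq:cauchy} and Lemma \ref{lem:vol}(1).
\end{proof}

\section{Quasi-monomiality}\label{sec:qm}

\subsection{Variations from jets}

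Raising the value of one element by $\delta$ can be expected to cost $\delta$ in log discrepancy. The next result finds an element for which the cost is only $\delta d/j$.

\begin{proposition}\label{prop:jets}
Let $v\in\Val$ have finite log discrepancy, and put $d=d(v)$. Suppose that $\lambda>0$ and an integer $j\ge1$ satisfy
\[
\ell\big(R/\fa_{>\lambda}(v)\big)>\binom{j-1+d}{d}.
\]
Then there is $f\in\fm$ with $v(f)\le\lambda$ and the following property. For all small $s>0$ there is $w\in\Val$ with
\[
w\ge v,\qquad w(f)\ge v(f)+sj,\qquad A(w)\le A(v)+sd.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: a relation along the diagonal.}
Choose $f_1,\dots,f_N\in R$ whose initial forms are a $k$-basis of $(\gr_vR)_{\le\lambda}$. Choose $t_1,\dots,t_\rho\in K^\times$ whose values $\theta_l>0$ form a basis of the group generated by the $v(f_i)$. Write $v(f_i)=\theta\cdot m_i$. By Perron's lemma we may assume that $m_i-m_{i'}\in\bZ_{\ge0}^\rho$ whenever $v(f_i)\ge v(f_{i'})$.

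In $\gr_vK$ we have $\bar f_i=b_i\bar t^{\,m_i}$ with $b_i\in k_v$. Let $B_0\subset k_v$ be a smooth finitely generated $k$-algebra containing the $b_i$, and let $e$ be its dimension. The graded ring $B=B_0[\bar t_1^{\pm1},\dots,\bar t_\rho^{\pm1}]\subset\gr_vK$ is smooth of dimension $d'=e+\rho\le d$. Let $\mathfrak D\subset B\otimes_kB$ be the ideal of the diagonal.

The degree $0$ part of $(B\otimes B)/\mathfrak D^j$ is projective of rank $\binom{j-1+d'}{d'}<N$ over the second copy of $B_0$. So there are $q_i\in B_0$, not all zero, with $\sum_i\bar f_i\otimes q_i\bar t^{-m_i}\in\mathfrak D^j$. Discard the indices with $q_i=0$, and renumber so that $v(f_1)$ is largest. Then
\[
F_0\coloneqq\sum_i\bar f_i\otimes q_i\bar t^{\,m_1-m_i}\in\mathfrak D^j,\qquad m_1-m_i\in\bZ_{\ge0}^\rho .
\]

Choose a closed point $o\in\Spec B_0$ with $q_1(o)\ne0$. After localizing $B_0$, we have \'etale coordinates $z_1,\dots,z_e$ vanishing at $o$. Let $\xi_1,\dots,\xi_{d'}$ be the elements $z_l\otimes1-1\otimes z_l$ and $\bar t_l\otimes1-1\otimes\bar t_l$. They generate $\mathfrak D$ near the diagonal. So some $g_0\in1+\mathfrak D$ of degree $0$ satisfies
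\begin{equation}\label{eq:diag}
g_0F_0\in(\xi_1,\dots,\xi_{d'})^j.
\end{equation}

\emph{Step 2: an extension of $v$, and an arc.}
Put $\tR=R[[Z_1,\dots,Z_e,T_1,\dots,T_\rho]]$. Let $u$ be the extension of $v$ in Proposition \ref{prop:restr}(1) with $u(Z_l)=0$ and $u(T_l)=\theta_l$. Then
\[
A(u)\le A(v)+\textstyle\sum_l\theta_l,\qquad\gr_u\tR=\gr_vR\otimes_kk[[Z]][T].
\]
Taylor expansion at $o$ embeds $B_0$ in $k[[Z]]$. Let $\kappa$ be an algebraically closed field containing $k_v$ and $k((Z))$, with the two copies of $B_0$ identified. Let $(\bK,v)$ be a complete algebraically closed extension of $(K,v)$ with residue field $\kappa$.

The field $\bK$ contains a copy of $W(\kappa)$ extending $W$. To see this, lift a transcendence basis of $\kappa/k$ together with compatible $p$-power roots, and apply Hensel's lemma. By Cohen's theorem \cite[Theorem 29.2]{Mat86}, the inclusion $k[[Z]]\subset\kappa$ lifts to a $W$-algebra map $W[[Z]]\to W(\kappa)$. Now $R[[Z]]$ is the $\fm$-adic completion of $R\otimes_WW[[Z]]$. We therefore get an $R$-algebra map
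\[
\varphi\colon\tR\to\cO_\bK,\qquad T_l\mapsto t_l.
\]
Put $u_\infty=v\circ\varphi$. It is a multiplicative seminorm with $u_\infty\ge u$. For $0\ne F\in\tR$, we have $u_\infty(F)=u(F)$ exactly when $\bar F$ is not killed by the induced map $\bar\varphi\colon\gr_u\tR\to\gr_v\bK$.

Map $B\otimes B$ to $\gr_vK\otimes k[[Z]][T^{\pm1}]$, using the inclusion on the first factor, and Taylor expansion and $\bar t_l\mapsto T_l$ on the second. The target is a homogeneous localization of $\gr_u\tR$, and $\bar\varphi$ extends to it. The composite $B\otimes B\to\gr_v\bK$ is multiplication. So it kills the $\xi_l$ and sends $g_0$ to $1$.

Lift the Taylor series of $q_i$ to $\widetilde q_i\in W[[Z]]$, and put
\[
F=\sum_if_i\,\widetilde q_i\,T^{m_1-m_i},\qquad f=F(0).
\]
Since $q_1(o)\ne0$ and the $\bar f_i$ are linearly independent, $v(f)=u(F)=v(f_1)\le\lambda$. Clear denominators in \eqref{eq:diag} and lift the result to $\tR$. We obtain nonzero $g,\zeta_1,\dots,\zeta_{d'}\in\tR$ with $u_\infty(g)=u(g)$ and $u_\infty(\zeta_l)>u(\zeta_l)$, and a relation
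\begin{equation}\label{eq:rel}
gF=\sum_{|\alpha|=j}a_\alpha\zeta^\alpha+F',\qquad u(a_\alpha\zeta^\alpha)\ge u(gF),\quad u(F')>u(gF).
\end{equation}
The element of Lemma \ref{lem:test} for $\tR$ lies in $R$, where $u_\infty=u$. So we may assume that it divides $g$.

\emph{Step 3: raising the $\zeta_l$.}
Let $s>0$ satisfy $s\le u_\infty(\zeta_l)-u(\zeta_l)$ for all $l$, and $sj\le u(F')-u(gF)$. For $H\in\tR$ put
\[
\chi(H)=\sup\ \min_\alpha\big(u(c_\alpha\zeta^\alpha)+s|\alpha|\big),
\]
where the supremum is over all finite expressions $H=\sum c_\alpha\zeta^\alpha$ with $c_\alpha\in\tR$. Then $u\le\chi\le u_\infty$. Hence $\chi$ is a seminorm and $\widehat\chi(g)=u(g)$. By \eqref{eq:rel}, $\chi(gF)\ge u(gF)+sj$.

We claim that $A(\chi)\le A(u)+sd$. Let $x\in\ttau(\prod(c_\alpha\zeta^\alpha)^{t_\alpha})$, and put $\gamma=\sum t_\alpha\alpha$. Then $x\in\zeta^{\lfloor\gamma\rfloor}\tR$, so
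\[
\chi(x)\ge u(x)+s(|\gamma|-d)\ge\sum_\alpha t_\alpha\big(u(c_\alpha\zeta^\alpha)+s|\alpha|\big)-A(u)-sd.
\]
The claim follows from Lemma \ref{lem:sum}.

\emph{Step 4: restriction to $R$.}
Proposition \ref{prop:extract} gives a valuation $u'\ge\chi$ on $\tR$ with $u'(g)=u(g)$ and $A(u')\le A(v)+\sum_l\theta_l+sd$. Then $u'(F)\ge v(f)+sj$ and $u'(T_l)\ge\theta_l$. Proposition \ref{prop:restr}(2), applied to $u'$, gives $w$. Finally $f\in\fm$, because $w(f)>0$.
\end{proof}

\begin{corollary}\label{cor:abh}
The minimizer $v$ in Proposition \ref{prop:min} satisfies $d(v)=n$.
\end{corollary}

\begin{proof}
Let $\lambda,j,f,w$ be as in Proposition \ref{prop:jets}. Then $w\in\mathcal C$, since $w\ge v$. By minimality and Lemma \ref{lem:vol}(2),
\[
0\le\cE(w)-\cE(v)\le sd-\epsilon\vol(v)\,\frac{sj}{v(f)+sj}.
\]
Dividing by $s$ and letting $s\to0$ gives $j\le d\lambda/(\epsilon\vol(v))$. So the hypothesis of Proposition \ref{prop:jets} fails for all larger $j$. This means that $\ell(R/\fa_{>\lambda}(v))=O(\lambda^d)$. As $\vol(v)>0$, we get $d=n$.
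\end{proof}

\subsection{Local uniformization}

Abhyankar valuations are known to admit local uniformization in equal characteristic \cite{KK05,Tei14}. Over a discrete valuation ring, \cite{KK05} imposes conditions on the ramification, which we cannot guarantee. So we give a direct proof by counting volumes.

\begin{proposition}\label{prop:lu}
If $v\in\Val$ satisfies $d(v)=n$ and $\vol(v)>0$, then $v$ is quasi-monomial.
\end{proposition}

\begin{proof}
Let $\Gamma\cong\bZ^\rho$ be the value group, and put $V=\vol(v)$. We measure the growth of a graded space or semigroup by the size of its part of degree at most $\lambda$, divided by $\lambda^n/n!$.

\emph{Step 1: approximating the graded ring.}
Choose a $\bZ^{n-\rho}$-valued valuation of $k_v/k$ with residue field $k$, and write $\gr_vK=k_v[\Gamma]$. The nonzero homogeneous elements of $\gr_vR$ then give a semigroup $\Sigma\subset\Gamma\times\bZ^{n-\rho}$. It generates this lattice and has growth $V$.

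A finitely generated subsemigroup that generates the lattice contains all lattice points of a translate of its cone \cite[\S1]{KK12}. So its growth is $n!$ times the volume of its cone truncated in degree $1$. These volumes are at most $V/n!$, and they increase to the volume of the truncated cone of $\Sigma$. The latter is therefore bounded, and counting its lattice points shows that its volume is $V/n!$. Hence some finitely generated $\Sigma'\subset\Sigma$ has growth greater than $\frac23V$.

Choose $m$ with $\e(\fa_m(v))<\frac43Vm^n$. Choose nonzero $x_1,\dots,x_q\in\fm$ that include generators of $\fm$, generators of $\fa_m(v)$, and lifts of the nonzero generators of $\Sigma'$. Let $\chi\le v$ be the order function of the filtration $(x^\alpha:v(x^\alpha)\ge\lambda)$. Its graded ring $H$ is finitely generated over $k$ and has growth less than $\frac43V$. Let $\fp$ be the kernel of $H\to\gr_vR$. Then $H/\fp$ has growth greater than $\frac23V$.

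If a homogeneous $b\in\fp$ had its annihilator inside $\fp$, then $Hb\subset\fp$ would surject onto a shift of $H/\fp$. The growth of $H$ would then exceed $\frac43V$. So $\fp$ is killed by a homogeneous element outside $\fp$. Lift this element to $g\in R$, so that $\chi(g)=v(g)$.

\emph{Step 2: for $0\ne f\in R$ and $N\gg0$ we have $\chi(g^Nf)=v(g^Nf)$.}
Lift homogeneous generators of $\fp$ to $p_i\in R$. Choose $\delta>0$ with
\[
v(p_i)\ge\chi(p_i)+\delta,\qquad\chi(gp_i)\ge\chi(g)+\chi(p_i)+\delta.
\]
Put $\mu=\min\{v(f),\chi(f)+\delta\}$. An element with $\chi<\mu\le v$ has its initial form in $\fp$. So we can raise its $\chi$-value by subtracting a combination of the $p_i$. The values of $\chi$ form a discrete set, so after finitely many steps
\[
f=\textstyle\sum a_ip_i+f',\qquad\chi(a_i)+\chi(p_i)\ge\chi(f),\quad\chi(f')\ge\mu.
\]
Thus $\chi(gf)\ge v(g)+\mu$. Each multiplication by $g$ therefore lowers $v-\chi$ by $\delta$ or makes it zero.

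\emph{Step 3: a regular model.}
Let $\cO_\infty$ be the localization of $R[x^\alpha:\alpha\in\bZ^q,\ v(x^\alpha)\ge0]$ at the center of $v$. If $\chi(f)=v(f)$, then $f$ is a Laurent monomial in $x$ times a unit of $\cO_\infty$. By Step 2, the same holds for every $f\in K^\times$. In particular $\bZ^q\to\Gamma$ is onto, and we fix a splitting.

Let $(\cO_1,\fm_1)$ be the localization of $R[x^\alpha:v(x^\alpha)=0]$ at the center of $v$. A basis of $\Gamma$ consisting of positive elements gives monomials $y_1,\dots,y_\rho$. Let $\cO_y$ be the localization of $\cO_1[y]$ at the center of $v$. Its maximal ideal is $(\fm_1,y_1,\dots,y_\rho)$. By Perron's lemma, $\cO_\infty$ is the directed union of the $\cO_y$.

Each of the finitely many generators of $\fm_1$ is a unit of $\cO_\infty$ times a monomial of positive value. So $\fm_1\subset(y)\cO_y$ for a suitable basis. Since $\dim\cO_y\ge\rho$ by Abhyankar's inequality, $\cO_y$ is then regular with parameters $y_i$. It is a local ring of a model. The values $v(y_i)$ are linearly independent over $\bQ$, so $v$ is the monomial valuation with these weights.
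\end{proof}

\section{Proof of the main results}\label{sec:proof}

By Corollary \ref{cor:izumi}, inequality \eqref{eq:izumi} holds. The next two proofs use no other assumption on $(X,\Delta)$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) Take $\mathcal C=\Val$ and $\epsilon=1$. If $A(w)<\infty$, then $t\mapsto\cE(tw)$ has a unique minimum on $\bR_{>0}$. Its value is $\nvol(w)^{1/(n+1)}$ times a constant depending only on $n$. So minimizers of $\nvol$, up to scaling, correspond to minimizers of $\cE$. Apply Proposition \ref{prop:min}.

(2) The minimizer is quasi-monomial by Corollary \ref{cor:abh} and Proposition \ref{prop:lu}. Approximating its weights by rational ones gives $\nvol(v)=\nvol(X,\Delta)$. This number is positive by \eqref{eq:pos}.

For the upper bound, choose a prime $\mathfrak q$ with $\dim R/\mathfrak q=1$, with $h\notin\mathfrak q$, and with $R_{\mathfrak q}$ regular. The normalization $V$ of $R/\mathfrak q$ is a complete discrete valuation ring with residue field $k$. Map $\tR=R[[T]]$ onto $V$ by sending $T$ to a uniformizer. The kernel $\mathfrak P$ is a regular point of codimension $n$ at which $h$ is a unit. So $A(\ord_{\mathfrak P})\le n$ by Proposition \ref{prop:compare}(1).

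Proposition \ref{prop:restr}(2) gives $w\in\Val$ such that $A(w)\le n$ and $\fa_i(w)$ contains the image of $\mathfrak P^{(i)}$ for all $i$. Since $T$ is a nonzerodivisor modulo $\mathfrak P^{(i)}$ and a uniformizer of $V$, this image has colength $\binom{n+i-1}{n}$. Thus $\vol(w)\le1$ and $\nvol(w)\le n^n$.

(3) Let $\fc_\bullet$ be the midpoint of $v$ and $w$. Proposition \ref{prop:geod} gives a valuation with $A\le1$ and $\vol\le\e(\fc_\bullet)$. So $\e(\fc_\bullet)\ge\nvol(v)$. Apply Proposition \ref{prop:uc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lct}]
(1) Let $w(\fa_\bullet)=1$ and $A(w)<\infty$. Let $v_\epsilon$ minimize $\cE$ on $\mathcal C=\{w':w'(\fa_\bullet)\ge1\}$. Then $A(v_\epsilon)\le A(w)+\epsilon\vol(w)$. By Section \ref{sec:qm}, $v_\epsilon$ is quasi-monomial. Increasing its weights slightly to rational numbers gives divisorial valuations in $\mathcal C$. Hence $\lct(\fa_\bullet)\le A(v_\epsilon)$, and we let $\epsilon\to0$. The opposite inequality is clear.

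(2) Choose divisorial $v_i$ with $v_i(\fa_{\bullet,i})=1$ and $A(v_i)$ close to $\lct(\fa_{\bullet,i})$. The geodesic between $v_0$ and $v_1$ contains $\fa_{\bullet,t}$. So Proposition \ref{prop:geod} gives $w$ with $w(\fa_{\bullet,t})\ge1$ and $A(w)\le(1-t)A(v_0)+tA(v_1)$. Apply (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:degree}]
Write $X'=\Spec S$, and use the same $Q$, $h$ and $r$ for $S$. Let $A'$ be the resulting log discrepancy. By Lemma \ref{lem:galois}, the test ideal of $f^t$ on $R$ is contained in the one on $S$, for $f\in R$. Hence $A'(w)\ge A(w|_R)$ for every valuation $w$ on $S$.

The element of Lemma \ref{lem:test} for $S$ lies in $R$. So \eqref{eq:izumi} for $R$ and \eqref{eq:lin} for $S$ give \eqref{eq:izumi} for $S$. The conclusions of Theorem \ref{thm:main} therefore hold for $(X',\Delta')$.

By uniqueness, the minimizer $w$ on $S$ is $G$-invariant. Put $v=w|_R$. For $f\in S$, the $i$-th elementary symmetric function of the conjugates of $f$ has $v$-value at least $i\,w(f)$. It follows that $u(f)\ge w(f)\,u(\fa_\bullet(v)S)$ for every valuation $u$ centered at the closed point of $X'$. So $\fa_\bullet(w)$ lies in the saturation of $\fa_\bullet(v)S$. Saturation preserves multiplicity \cite[Theorem 1.4]{BLQ24}, and so
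\[
\vol(w)\ge\e(\fa_\bullet(v)S)=|G|\vol(v).
\]
This gives $\nvol(w)\ge|G|\,\nvol(v)\ge|G|\,\nvol(X,\Delta)$.

Suppose that $p\nmid|G|$, and let $v\in\Val$ be divisorial. Its extensions $w_i$ to $S$ are tamely ramified, so $A'(w_i)=A(v)$ by the Hurwitz formula. The seminorm $\min_iw_i$ has log discrepancy at most $A(v)$, and its filtration contains $\fa_\bullet(v)S$. Proposition \ref{prop:extract} gives a valuation on $S$ of normalized volume at most $|G|\,\nvol(v)$. Take the infimum over $v$.
\end{proof}

\section{Discussions}\label{sec:disc}

\subsection{The role of the log resolution}

Theorems \ref{thm:main}--\ref{thm:degree} hold for every pair satisfying \eqref{eq:izumi}. By \eqref{eq:lin}, it is enough that $w(c)\le C\,A(w)$ for all $w\in\Val$. This holds, for example, whenever $\tau(c^t)=R$ for some $t>0$, and then no resolution is needed. We do not know whether the resolution can always be dispensed with.

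\begin{question}
Does \eqref{eq:izumi} hold as soon as $A_{X,\Delta}(E)>0$ for every prime divisor $E$ over $X$?
\end{question}

\subsection{Finite generation}

We have not proved the analogue of the finite generation theorem of \cite{XZ25}. For the minimizer $v$, the ring $\gr_vR$ is a domain over $k$ that is canonically attached to $(X,\Delta)$. The proof of Proposition \ref{prop:lu} shows only that it becomes finitely generated after inverting one homogeneous element.

\begin{question}
Is $\gr_vR$ finitely generated? If so, is its normalization the ring of a K-semistable log Fano cone over $k$?
\end{question}

A positive answer would give a canonical degeneration of a singularity of mixed characteristic to a cone in characteristic $p$.

\begin{thebibliography}{BMP23}

\bibitem[Abh56]{Abh56} S. Abhyankar, \emph{On the valuations centered in a local domain}, Amer. J. Math. 78 (1956).

\bibitem[Ber90]{Ber90} V. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.

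\bibitem[Bha20]{Bha20} B. Bhatt, \emph{Cohen--Macaulayness of absolute integral closures}, arXiv:2008.08070.

\bibitem[BMP23]{BMP23} B. Bhatt, L. Ma, Z. Patakfalvi, K. Schwede, K. Tucker, J. Waldron, J. Witaszek, \emph{Globally $+$-regular varieties and the minimal model program for threefolds in mixed characteristic}, Publ. Math. IH\'ES 138 (2023).

\bibitem[BMP24]{BMP24} B. Bhatt, L. Ma, Z. Patakfalvi, K. Schwede, K. Tucker, J. Waldron, J. Witaszek, \emph{Test ideals in mixed characteristic: a unified theory up to perturbation}, with an appendix by R. Datta, arXiv:2401.00615.

\bibitem[Blu18]{Blu18} H. Blum, \emph{Existence of valuations with smallest normalized volume}, Compos. Math. 154 (2018).

\bibitem[BLQ24]{BLQ24} H. Blum, Y. Liu, L. Qi, \emph{Convexity of multiplicities of filtrations on local rings}, Compos. Math. 160 (2024).

\bibitem[BFJ08]{BFJ08} S. Boucksom, C. Favre, M. Jonsson, \emph{Valuations and plurisubharmonic singularities}, Publ. RIMS 44 (2008).

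\bibitem[Can17]{Can17} E. Canton, \emph{Berkovich log discrepancies in positive characteristic}, arXiv:1711.03002.

\bibitem[CP19]{CP19} V. Cossart, O. Piltant, \emph{Resolution of singularities of arithmetical threefolds}, J. Algebra 529 (2019).

\bibitem[Cut14]{Cut14} S. D. Cutkosky, \emph{Asymptotic multiplicities of graded families of ideals and linear series}, Adv. Math. 264 (2014).

\bibitem[HLS24]{HLS24} C. Hacon, A. Lamarche, K. Schwede, \emph{Global generation of test ideals in mixed characteristic and applications}, arXiv:2106.14329.

\bibitem[JM12]{JM12} M. Jonsson, M. Musta\c t\u a, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier 62 (2012).

\bibitem[KK12]{KK12} K. Kaveh, A. Khovanskii, \emph{Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory}, Ann. of Math. 176 (2012).

\bibitem[KK05]{KK05} H. Knaf, F.-V. Kuhlmann, \emph{Abhyankar places admit local uniformization in any characteristic}, Ann. Sci. \'Ec. Norm. Sup\'er. 38 (2005).

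\bibitem[Li18]{Li18} C. Li, \emph{Minimizing normalized volumes of valuations}, Math. Z. 289 (2018).

\bibitem[LX19]{LX19} Y. Liu, C. Xu, \emph{K-stability of cubic threefolds}, Duke Math. J. 168 (2019).

\bibitem[Liu26]{Liu26} Z. Liu, \emph{The finite degree formula for normalized volumes}, arXiv:2607.27032.

\bibitem[MS21]{MS21} L. Ma, K. Schwede, \emph{Singularities in mixed characteristic via perfectoid big Cohen--Macaulay algebras}, Duke Math. J. 170 (2021).

\bibitem[Mat86]{Mat86} H. Matsumura, \emph{Commutative ring theory}, Cambridge Univ. Press, 1986.

\bibitem[Qi24]{Qi24} L. Qi, \emph{On the geometry of spaces of filtrations on local rings}, arXiv preprint, 2024.

\bibitem[Ree89]{Ree89} D. Rees, \emph{Izumi's theorem}, in Commutative algebra, MSRI Publ. 15, Springer, 1989.

\bibitem[RS24]{RS24} S. Rodr\'iguez-Villalobos, K. Schwede, \emph{The Brian\c con--Skoda theorem via weak functoriality of big Cohen--Macaulay algebras}, arXiv:2406.02433.

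\bibitem[TY23]{TY23} T. Takamatsu, S. Yoshikawa, \emph{Minimal model program for semi-stable threefolds in mixed characteristic}, J. Algebraic Geom. 32 (2023).

\bibitem[Tei14]{Tei14} B. Teissier, \emph{Overweight deformations of affine toric varieties and local uniformization}, arXiv:1401.5204.

\bibitem[Xu20]{Xu20} C. Xu, \emph{A minimizing valuation is quasi-monomial}, Ann. of Math. 191 (2020).

\bibitem[XZ21]{XZ21} C. Xu, Z. Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math. 9 (2021).

\bibitem[XZ25]{XZ25} C. Xu, Z. Zhuang, \emph{Stable degenerations of singularities}, J. Amer. Math. Soc. 38 (2025).

\end{thebibliography}

\end{document}
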